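\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{\textsc{Lemma}}
\newtheorem{theorem}{\textsc{Theorem}}
\newtheorem{definition}{\textsc{Definition}}
\newtheorem{proposition}{\textsc{Proposition}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Sk}{\mathsf{Sk}}
\newcommand{\Col}{\mathit{Col}}
\newcommand{\Len}{\mathit{Len}}
\newcommand{\Rec}{\mathit{Rec}}
\newcommand{\Edge}{\mathit{Edge}}
\newcommand{\Inv}{\mathsf{Inv}}
\newcommand{\Cost}{\mathrm{Cost}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\dep}{\mathrm{depth}}

\begin{document}
\title{The cost of eliminating a Skolem function\\ in first-order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that one unary Skolem function can shorten first-order proofs by a non-elementary amount, even when arbitrary cuts are allowed. This answers a question of Pudl\'ak for the predicate calculus with equality. We give sentences that have proofs of $O(n^2)$ symbols from a fixed Skolem axiom, and whose proofs without it have more lines than a tower of $n$ exponentials. Conversely, a tower whose height is linear in the depth of the cut formulas is always enough. This upper bound uses the quantitative study of interactions in game semantics. For the lower bound, we measure a proof by its views, discard its formulas, and analyse the combinatorial rewriting that remains.
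\end{abstract}

\section{Introduction}

Few steps in logic are as routine as giving a name to a witness. Having proved $\forall x\exists y\,\varphi(x,y)$, one introduces a function symbol $f$ and assumes $\forall x\,\varphi(x,f(x))$. Clausal theorem provers begin in this way, and Hilbert's $\varepsilon$-calculus is built on the same operation. It is also harmless for provability, since a sentence without $f$ that can be proved with the new axiom can be proved without it.

Its effect on the \emph{length} of proofs is much less clear. The usual way of removing $f$ goes through cut elimination, whose cost is a tower of exponentials. This looks wasteful, because the resulting proof is allowed to have cuts. Pudl\'ak asked whether there is a formula $\varphi$, with $\forall x\exists y\,\varphi$ logically valid, whose Skolem axiom gives a superexponential speed-up over the predicate calculus \cite[Problem 22]{CK}. Avigad \cite{Avigad} proved that the cost is polynomial in theories that can code finite functions. For pure logic with unrestricted cuts, we know of no earlier superpolynomial lower bound.

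We answer the question positively. The result has a parallel in Clairambault's analysis of interactions in arena games \cite{C11}. There, a strategy is reduced to a single number, the size of its largest \emph{view}, that is, of the part of the past to which it can refer. Two strategies with small views can nevertheless interact for a tower of steps. Now a proof is a strategy, whose view consists of the free variables of the current sequent, and a cut starts an interaction. A Skolem function escapes this discipline. If a witness $f(i)$ is produced anywhere in the interaction, then the same witness is available wherever $i$ is. A proof without $f$ can keep a witness only by holding it in view. We will exhibit sentences for which the removal of $f$ turns the length of an interaction into the size of a view.

The example is easy to describe. There are non-empty classes of points, indexed by numbers. Pairs of points from different classes receive one of $r$ colours, and no triangle is monochromatic. With a function choosing a point in each class, the colouring becomes a colouring of pairs of numbers, and Ramsey's theorem gives a contradiction. This argument stays short when $r$ is a tower of exponentials. Without the function, no contradiction is visible to a proof that holds at most $r$ points at a time.

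Throughout, first-order logic includes equality, so that $f$ maps equal arguments to equal values. The example depends on this, as we show in Section~\ref{sec:app}.

\paragraph{Outline.} Section 2 fixes the proof system and the measures on proofs, and states the question as the estimation of a cost function. In Section 3 we forget the formulas of a proof in two ways. The branches of a proof without $f$ are simulated by a rewriting of coloured graphs, and the execution of cuts is simulated by the rewriting of agents from \cite{C11}. Section 4 derives the upper bound and then the lower bound, which is the main result, and applies the latter to Skolemisation and to the $\varepsilon$-calculus. Two syntactic arguments are given in the appendix.

\paragraph{Related works.} Efficient eliminations of Skolem functions are known under restrictions on the theory \cite{Avigad} or on the proof \cite{deNivelle,Komara}. For cut-free proofs, Baaz, Hetzl and Weller \cite{BHW} give exponential bounds. The non-elementary speed-ups of \cite{BL,AB} are also over cut-free systems, whereas our lower bound has to hold against every choice of cut formulas.

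Several ingredients are borrowed. Colourings without monochromatic triangles were introduced into algebraic logic by Monk \cite{Monk}, and amalgamation arguments are the standard tool for showing that a proof needs many variables \cite{HHM}. The short proofs use Solovay's shortening of inductive classes, with a device of Ferrante and Rackoff to keep the formulas small; see \cite{Pudlak} for both. Otto \cite{Otto} used the choice of representatives of classes to show that a choice operator adds expressive power over finite structures. What we add is the combination of these tools: the proof may use arithmetic freely on the names of the classes, while the points themselves cannot be coded.

The reading of cuts as interactions is due to Coquand \cite{Coquand}; see also \cite{Aschieri}. The numerical bound of \cite{C11} is needed only for our upper bound. Bounds of that form also follow from cut elimination \cite{Zhang,Gerhardy}, and we include one to show that the lower bound has the right shape.

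\section{First-order proofs}

\subsection{Formulas and sequents}

Let $L$ be a finite relational vocabulary containing $=$, and let $f$ be a unary function symbol. Formulas are built from literals by $\vee,\wedge,\exists,\forall$, and are taken up to renaming of bound variables. Negation is defined by De Morgan's laws, and $\to,\leftrightarrow$ are abbreviations. A \textbf{sequent} is a finite set of formulas, read as their disjunction. The axioms are the sequents $\Gamma,A,\neg A$, and the rules are:
\[
\frac{\Gamma,A_i}{\Gamma,A_0\vee A_1}\qquad
\frac{\Gamma,A\quad\Gamma,B}{\Gamma,A\wedge B}\qquad
\frac{\Gamma,A[t/x]}{\Gamma,\exists xA}\qquad
\frac{\Gamma,A[z/x]}{\Gamma,\forall xA}\qquad
\frac{\Gamma,C\quad\Gamma,\neg C}{\Gamma}
\]
In the $\forall$-rule the \emph{eigenvariable} $z$ is not free in the conclusion. The last rule is the \emph{cut}. A premise may be any subset of the one displayed, so weakening is built in. A \textbf{proof} is a sequence of sequents, each an axiom or inferred from earlier ones. A \emph{branch} goes from the last sequent towards an axiom by choosing premises. The \emph{height} of a proof is the largest number of inferences on a branch.

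This calculus is polynomially equivalent to the usual Hilbert and natural deduction systems (see \cite{Pudlak}), so the existence of a non-elementary speed-up does not depend on our choice.

\subsection{Classes of proofs}

Let $\Eq$ be the conjunction of the universal sentences saying that $=$ is an equivalence and a congruence for the symbols of $L$. Let $\varphi(x,y)$ be an $L$-formula such that $\forall x\exists y\,\varphi$ is valid, and let $\Psi$ be an $L$-sentence.

\paragraph{Plain proofs.} A \textbf{plain proof} of $\Psi$ is a proof of $\neg\Eq,\Psi$ in which $f$ does not occur.

\paragraph{Skolem proofs.} A \textbf{Skolem proof} of $\Psi$ is a proof of $\neg\Eq,\neg\Ext,\neg\Sk,\Psi$, where
\[
\Sk=\forall x\,\varphi(x,f(x)),\qquad \Ext=\forall x\forall x'\,(x=x'\to f(x)=f(x')).
\]
Here $\Ext$ is the equality axiom of the new symbol. The symbol $f$ may occur anywhere in the proof, including under quantifiers in cut formulas.

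\subsection{Size of proofs and views}

The \textbf{length} of a proof is its number of symbols, a variable counting as one symbol. The \textbf{view} at a sequent is the set of its free variables.

A formula that is not a literal is \emph{positive} if it begins with $\vee$ or $\exists$, and \emph{negative} otherwise. Its \textbf{depth} counts alternations. Literals have depth $0$. For any other $A$, each immediate subformula $B$ contributes $\dep(B)$ if it has the same sign as $A$, and $\dep(B)+1$ if it is a literal or has the opposite sign; $\dep(A)$ is the largest contribution. The depth of a proof is the largest depth of its cut formulas.

We write $2_0^x=x$ and $2_{k+1}^x=2^{2_k^x}$. Let $\Cost_\varphi(\ell)$ be the least number such that every sentence with a Skolem proof of length at most $\ell$ has a plain proof of length at most $\Cost_\varphi(\ell)$. Pudl\'ak's question is how fast this function can grow for a fixed $\varphi$.

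\section{Views and rewriting}

\subsection{Boards}

In this subsection and the next, formulas do not contain $f$. Suppose that $L$ contains a binary symbol $P$ and a ternary symbol $\Edge$. Call its other symbols, except $=$, \emph{numerical}. We fix an interpretation of the numerical symbols over $\N$, a number $r\geq1$, and an infinite set $\mathit{Pt}$ of \emph{points} disjoint from $\N$. A \emph{colour} is a number below $r$.

\begin{definition}
A \textbf{board} is a finite set $V$ of points, together with a \emph{class} in $\N$ for each point and a colour for each pair of distinct points, such that no triangle is monochromatic.
\end{definition}

Boards are rewritten by two rules, deleting points and adding one point, both of which leave the other classes and colours unchanged. The only combinatorial fact we need is that an addition made to a part of a board can be made to the whole.

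\begin{lemma}[Extension lemma]\label{lem:ext}
Let $V$ be a board with at most $r$ points and let $V_0$ be a sub-board. Let $W$ be a board obtained from $V_0$ by adding a point $e\notin V$. Then some board on $V\cup\{e\}$ has both $V$ and $W$ as sub-boards.
\end{lemma}
\begin{proof}
The edges from $e$ to $V_0$ use at most $|V_0|$ colours, so at least $|V\setminus V_0|$ colours are unused at $e$. Give distinct unused colours to the edges from $e$ to $V\setminus V_0$. A triangle that lies neither in $V$ nor in $W$ contains $e$ and a point of $V\setminus V_0$. Its two edges at $e$ have different colours.
\end{proof}

A board $V$ defines an $L$-structure $M_V$ on $\N\cup V$. Equality is identity. The numerical symbols have their fixed meaning, and are false as soon as an argument is a point. The atom $P(i,x)$ says that $x$ is a point of class $i$. The atom $\Edge(x,y,c)$ says that $x$ and $y$ are distinct points joined by the colour $c$.

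We evaluate formulas on boards so that a quantifier sees only the points named by its free variables. If $\alpha$ assigns elements of $\N\cup V$ to the free variables of $A$, let $V[A,\alpha]$ be the sub-board formed by the points among their values.

\begin{definition}
We define when $A$ \textbf{holds} at $(V,\alpha)$ by induction on $A$. Literals are evaluated in $M_V$, and $\vee,\wedge$ have their usual meaning. Let $A$ be $\exists xB$ or $\forall xB$. A \textbf{trial} for $A$ at $(V,\alpha)$ is a pair $(W,e)$, where $W$ is a board obtained from $V[A,\alpha]$ by adding at most one point, and $e\in\N\cup W$. Then $\exists xB$ (resp.\ $\forall xB$) holds if $B$ holds at $(W,\alpha[x\mapsto e])$ for some trial (resp.\ for all trials). A formula that does not hold \textbf{fails}.
\end{definition}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Exactly one of $A$ and $\neg A$ holds at $(V,\alpha)$.
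\item Whether $A$ holds depends only on $V[A,\alpha]$ and on the values of the free variables of $A$, and is invariant under renaming of points.
\item $A[y/x]$ holds at $(V,\alpha)$ if and only if $A$ holds at $(V,\alpha[x\mapsto\alpha(y)])$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each item is proved by induction on $A$. For (1), the formulas $A$ and $\neg A$ have the same trials. For (2), the trials are defined from the stated data alone. For (3), the free variables on the two sides name the same points, so the two sides have the same trials.
\end{proof}

A sentence is said to hold if it holds at the empty board. Let $M_\infty$ be the structure on $\N\cup\mathit{Pt}$ that interprets equality and the numerical symbols as above.

\begin{lemma}\label{lem:true}
\begin{enumerate}
\item If $B$ is quantifier-free and $\forall\vec x\,B$ is a sentence true in every $M_V$, then it holds.
\item Suppose that $A$ contains neither $P$ nor $\Edge$, and that each subformula of $A$ has at most $r$ free variables. Then $A$ holds at $(V,\alpha)$ if and only if it is true in $M_\infty$ under $\alpha$.
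\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every sequence of trials ends by evaluating $B$ in some $M_V$.

(2) We use induction on $A$, and by duality the only case to consider is $A=\exists xB$. A successful trial $(W,e)$ gives a witness $e$ in $M_\infty$. Conversely, let $e$ be a witness in $M_\infty$. If $e$ is a number or a point of $V[A,\alpha]$, it gives a trial directly. Otherwise $e$ can be added to $V[A,\alpha]$, which has at most $r$ points, by Lemma~\ref{lem:ext} with $V_0$ empty. In both cases the trial succeeds by induction.
\end{proof}

\subsection{Simulation of plain proofs}

A \textbf{position} for a sequent $\Gamma$ is a pair $(V,\alpha)$ at which all formulas of $\Gamma$ fail, and such that every point of $V$ is the value of a variable in the view at $\Gamma$. By Lemma~\ref{lem:basic}(1), an axiom has no position.

\begin{proposition}[Simulation by boards]\label{prop:boards}
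Let $(V,\alpha)$ be a position for the conclusion of an inference without $f$, and suppose $|V|\leq r$. Then some premise has a position whose board is obtained from $V$ by adding at most one point and then deleting points. A point is added only if the inference is a $\forall$-rule.
\end{proposition}
\begin{proof}
It is enough to make all formulas of one displayed premise fail. By Lemma~\ref{lem:basic}(2), we can then delete the points that the actual premise does not name. Variables that are free in a displayed premise but not in the conclusion receive the value $0$, except for the eigenvariable of a $\forall$-rule.

If $A_0\vee A_1$ fails then both disjuncts fail, and if $A\wedge B$ fails then one conjunct fails. For a cut, one of $C$ and $\neg C$ fails.

Suppose that $\exists xB$ fails and that the premise contains $B[y/x]$. Let $e=\alpha(y)$. Let $W$ be the sub-board of $V$ consisting of $V[\exists xB,\alpha]$, together with $e$ if it is a point. Then $(W,e)$ is a trial, so $B$ fails at $(W,\alpha[x\mapsto e])$. By Lemma~\ref{lem:basic}(2,3), $B[y/x]$ fails at $(V,\alpha)$.

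Suppose that $\forall xB$ fails and that the eigenvariable is $z$. Let $V_0=V[\forall xB,\alpha]$, and choose a trial $(W,e)$ at which $B$ fails. If $e\in\N\cup V_0$, put $V'=V$. Otherwise $e$ is the point added to $V_0$. Rename it so that $e\notin V$, and let $V'$ be given by Lemma~\ref{lem:ext}. By Lemma~\ref{lem:basic}(2,3), $B[z/x]$ fails at $(V',\alpha[z\mapsto e])$. The formulas of the conclusion still fail there, since $z$ is not free in them and $V$ is a sub-board of $V'$.
\end{proof}

\begin{proposition}\label{prop:views}
If $\Eq$ holds and $\Psi$ fails, then every plain proof of $\Psi$ has a view with more than $r$ variables, and a branch with more than $r$ inferences.
\end{proposition}
\begin{proof}
The empty board is a position for the last sequent. Apply Proposition~\ref{prop:boards} as long as the board has at most $r$ points. The branch that we follow is finite and cannot reach an axiom, so it reaches a position with more than $r$ points. Each of these points is the value of a variable in the view, and each was added by a different inference.
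\end{proof}

\subsection{Simulation of cuts by agents}

We now allow $f$, and measure how long the cuts of a proof can run. An \textbf{agent} \cite{C11} is a finite tree with natural numbers on its nodes and edges. We write $k[\{d_1\}a_1,\dots,\{d_p\}a_p]$ for the agent with root $k$ and subtrees $a_i$ attached by edges labelled $d_i$. We write $a\cdot_db$ for the result of attaching $b$ to the root of $a$ by an edge labelled $d$. For $k\geq1$ and $d_i\geq1$ there is a reduction
\[
k[\{d_1\}a_1,\dots,\{d_p\}a_p]\ \leadsto\ a_i\cdot_{d_i-1}(k-1)[\{d_1\}a_1,\dots,\{d_p\}a_p].
\]
Let $N(a)$ be the length of the longest reduction sequence from $a$. We use the following special case of \cite[Theorem 1]{C11}: for $h,e\geq1$,
\[
N(h[\{e\}h[]])\leq 2_{e-1}^{2h-1}.\tag{$*$}
\]

Call a proof \emph{normal} if it is a tree, has no cuts, and uses axioms $\Gamma,A,\neg A$ only for literals $A$. Two standard operations preserve normality and do not increase height \cite{Schw}. One is the substitution of a term for a free variable. The other is \emph{inversion}, which replaces a formula $A\wedge B$ of the conclusion by a chosen conjunct, or a formula $\forall xA$ by a chosen instance.

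Let $\Theta$ be a sequent. We define environments and closures over $\Theta$ by mutual induction.
\begin{itemize}
\item An \textbf{environment} $\rho$ is a finite map that sends positive formulas $C$ to closures for $C$.
\item A \textbf{closure} for $C$ is a pair $(\pi,\rho)$, where $\rho$ is an environment and $\pi$ is a normal proof of a subset of $\Theta\cup\dom\rho\cup\{\neg C\}$.
\end{itemize}
Both notions are preserved when $\Theta$ grows. A \textbf{state} is a triple $(\Theta,\pi,\rho)$, where $\rho$ is an environment over $\Theta$ and $\pi$ is a normal proof of a subset of $\Theta\cup\dom\rho$. From a state we build a proof of $\Theta$, starting at its last sequent, by cases on the last rule of $\pi$.
\begin{enumerate}
\item If $\pi$ is an axiom, its two literals are in $\Theta$. Then $\Theta$ is an axiom, and we stop.
\item If the principal formula is in $\Theta$, we output the same inference, with a fresh eigenvariable if there is one. For each premise, with proof $\pi_1$ and new formula $B$, we continue from $(\Theta\cup\{B\},\pi_1,\rho)$.
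\item Otherwise the principal formula is some $C\in\dom\rho$. There is one premise, with proof $\pi_1$, and its new formula $C'$ is a disjunct or an instance of $C$. Let $\rho(C)=(\pi',\rho')$. Inversion turns $\pi'$ into a normal proof $\pi''$ of a subset of $\Theta\cup\dom\rho'\cup\{\neg C'\}$.
\begin{enumerate}
\item If $C'$ is a literal, we output a cut on $C'$, and continue from the two states $(\Theta\cup\{C'\},\pi_1,\rho)$ and $(\Theta\cup\{\neg C'\},\pi'',\rho')$.
\item If $C'$ is positive, we continue from $(\Theta,\pi_1,\rho[C'\mapsto(\pi'',\rho')])$.
\item If $C'$ is negative, we continue from $(\Theta,\pi'',\rho'[\neg C'\mapsto(\pi_1,\rho)])$.
\end{enumerate}
\end{enumerate}
A step to a state whose proof is $\pi''$ is called a \emph{jump}. Every other step decreases the height of the current proof.

An agent $k[\{d_1\}a_1,\dots,\{d_p\}a_p]$ \textbf{covers} $(\pi,\rho)$ if $\pi$ has height at most $k$, and for each $C\in\dom\rho$ there is an $i$ such that $\dep(C)\leq d_i$ and $a_i$ covers $\rho(C)$. It covers a state if it covers its last two components.

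\begin{proposition}[Simulation by agents]\label{prop:agents}
Let $a$ cover a state. After a step that is not a jump, $a$ covers the new state. After a jump, some $a'$ with $a\leadsto a'$ covers the new state.
\end{proposition}
\begin{proof}
Write $a=k[\{d_1\}a_1,\dots,\{d_p\}a_p]$. Since $\pi$ is not an axiom we have $k\geq1$, and $b=(k-1)[\{d_1\}a_1,\dots,\{d_p\}a_p]$ covers $(\pi_1,\rho)$. So does $a$, which settles case 2 and the first state of case 3(a).

In case 3, choose $i$ such that $1\leq\dep(C)\leq d_i$ and $a_i$ covers $(\pi',\rho')$. Then $a_i$ also covers $(\pi'',\rho')$. In case 3(b) we have $\dep(C')\leq d_i$, so the same subtree $a_i$ accounts for the new entry of the environment.

For the jumps, take $a'=a_i\cdot_{d_i-1}b$. It covers $(\pi'',\rho')$, because attaching a subtree preserves covering. In case 3(c) we have $\dep(\neg C')\leq d_i-1$, so the new subtree $b$ accounts for the new entry.
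\end{proof}

\section{Cost of elimination}

\subsection{Upper bound}

Once the cuts have been executed, $f$ can be removed cheaply. The following lemma is a routine argument, which we give in Appendix~\ref{app:remove}.

\begin{lemma}[Naming lemma]\label{lem:naming}
If $\Psi$ has a Skolem proof of height $H$ whose cut formulas are literals, then it has a plain proof of length polynomial in $2^H$ and in the length of $\Psi$.
\end{lemma}

\begin{theorem}[Upper bound]\label{thm:upper}
Fix $L$ and $\varphi$. A sentence with a Skolem proof of length $\ell$ and depth $d$ has a plain proof of length at most $2_{d+2}^{O(\ell^2)}$.
\end{theorem}
\begin{proof}
Let $\Theta_0$ be the last sequent of the Skolem proof. Unfold the proof into a tree, and expand its axioms down to literals. Its height is then $O(\ell)$.

We next delay the cuts, as is done for redexes in \cite[Section 4.3]{C11}. For a cut formula $C$, let $\widehat C=\exists\vec z\,(C\wedge\neg C)$, where $\vec z$ is a non-empty list containing the free variables of $C$. This is a positive sentence of depth at most $d+2$. Replace each cut on $C$ by an $\wedge$-rule followed by $\exists$-rules introducing $\widehat C$, and carry $\widehat C$ down to the last sequent. The result is a normal proof $\pi$ of $\Theta_0$ together with the sentences $\widehat C$. Each $\neg\widehat C$ has a normal proof $\pi_C$ of height $O(\ell)$. Let $h=O(\ell^2)$ be a positive bound on the heights of all these proofs, and let $\rho(\widehat C)=(\pi_C,\emptyset)$.

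The state $(\Theta_0,\pi,\rho)$ is covered by $h[\{d+2\}h[]]$. By Proposition~\ref{prop:agents} and $(*)$, a sequence of steps from this state contains at most $2_{d+1}^{2h-1}$ jumps. All the proofs that occur have height at most $h$, so at most $h$ other steps can occur in a row. The construction therefore terminates. It yields a proof of $\Theta_0$ with cuts on literals only, of height at most $(h+1)(2_{d+1}^{2h-1}+1)$. We conclude by Lemma~\ref{lem:naming}.
\end{proof}

\subsection{Lower bound}

We now fix $L$. Besides $=$, $P$ and $\Edge$, it has the numerical symbols $Z$, $S$, $E$, $<$, $\Col$, $Q$, $\Len$ and $\Rec$. We take
\[
\varphi(i,y)\ =\ \exists x\,P(i,x)\to P(i,y),
\]
so that $\forall i\exists y\,\varphi$ is valid, and $\Sk$ says that $f$ chooses a point in each non-empty class.

\paragraph{The sentences.} Let $T$ be the conjunction of the universal closures of the following formulas.
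\begin{align}
&\exists x\,Z(x)\wedge\exists x\,\neg Z(x)\label{t1}\\
&Z(x)\wedge E(x,y,z)\to S(y,z)\label{t2}\\
&S(x,x')\wedge E(x',y,z)\to\exists w\,(E(x,y,w)\wedge E(x,w,z))\label{t3}\\
&Z(p)\to\exists g\,(\Len(g,p)\wedge\forall ijc\,\neg\Rec(g,i,j,c))\label{t4}\\
&\Len(g,p)\wedge S(p,p')\to\exists ij\,\bigl(i<j\wedge\forall c\,(\Col(c)\to\exists g'(\Len(g',p')\wedge U))\bigr)\label{t5}\\
&Q(p)\wedge\Len(g,p)\to\exists ijkc\,(\Rec(g,i,j,c)\wedge\Rec(g,i,k,c)\wedge\Rec(g,j,k,c))\label{t6}\\
&i<j\to\exists x\,P(i,x)\wedge\exists y\,P(j,y)\label{t7}\\
&i<j\wedge P(i,x)\wedge P(j,y)\to\exists c\,(\Col(c)\wedge\Edge(x,y,c))\label{t8}\\
&\neg(\Edge(x,y,c)\wedge\Edge(x,z,c)\wedge\Edge(y,z,c))\label{t9}
\end{align}
In (\ref{t5}), $U$ stands for
\[
\forall i'j'c'\,\bigl(\Rec(g',i',j',c')\to\Rec(g,i',j',c')\vee(i'=i\wedge j'=j\wedge c'=c)\bigr).
\]
For a formula $G(x)$, let $G^+(x)=\exists yz\,(Z(y)\wedge E(x,y,z)\wedge G(z))$. Put $G_0=Q$ and $G_{k+1}=G_k^+$. Our sentences, of length $O(n)$, are
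\[
\Psi_n\ =\ T\to\neg\exists x\,(Z(x)\wedge G_{n+2}(x)).
\]

\paragraph{Their meaning on boards.} Let $n\geq4$, and put $r=2_n^0\geq16$ and $m=2_{n+2}^0=2^{2^r}$. Enumerate the pairs $(i,j)$ with $i<j$ by increasing $j$, and for equal $j$ by increasing $i$. Fix a bijection between $\N$ and the finite lists of colours. A list of length $p$ is read as a colouring of the first $p$ pairs. We give $<$ its usual meaning, and interpret the other numerical symbols as follows.
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$Z(x)$ & $x=0$ & $\Col(c)$ & $c<r$\\
$S(x,y)$ & $y=x+1$ & $\Len(g,p)$ & the list $g$ has length $p$\\
$E(x,y,z)$ & $z=y+2^x$ & $\Rec(g,i,j,c)$ & $g$ gives the colour $c$ to $(i,j)$\\
$Q(p)$ & $p=m$ & &
\end{tabular}
\end{center}

\begin{lemma}[Consistency lemma]\label{lem:cons}
With this interpretation, $\Eq$ holds and $\Psi_n$ fails.
\end{lemma}
\begin{proof}
The conjuncts of $\Eq$ and sentence (\ref{t9}) hold by Lemma~\ref{lem:true}(1). Sentence (\ref{t7}) holds because a point of any class can be added to the empty board. For (\ref{t8}), the premises imply that $x$ and $y$ are points of different classes. They are therefore distinct, and their colour is a witness for $c$.

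Sentences (\ref{t1})--(\ref{t6}) and $\exists x(Z(x)\wedge G_{n+2}(x))$ contain neither $P$ nor $\Edge$, and their subformulas have at most $10\leq r$ free variables. By Lemma~\ref{lem:true}(2) it suffices to check them in $M_\infty$. This is immediate for (\ref{t1})--(\ref{t3}). For (\ref{t4}), take the empty list. For (\ref{t5}), take the first pair that $g$ does not colour, and let $g'$ be $g$ followed by $c$.

For (\ref{t6}), recall that every colouring of the pairs of a set of $3\cdot r!$ elements with $r$ colours has a monochromatic triangle \cite{GG}. Since $r\geq16$, we have $(3\cdot r!)^2\leq2^{4+2r^2}\leq m$. A list of length $m$ therefore colours all pairs of numbers below $3\cdot r!$, and records a monochromatic triangle.

Finally, $G_k(x)$ is true of a number $x$ exactly when $2_k^x=m$. Hence $G_{n+2}(0)$ is true.
\end{proof}

\paragraph{Their Skolem proofs.} Call a formula $I(x)$ \emph{inductive} if $Z(x)$ implies $I(x)$, and $I(x)\wedge S(x,x')$ implies $I(x')$. The plan is to find an inductive formula that excludes $Q$, and then to shorten it $n+2$ times. The shortening is the logical counterpart of the tower of Church numerals that produces long interactions in \cite{C11}. Its usual definition,
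\[
I^\circ(x)\ =\ \forall yz\,(E(x,y,z)\wedge I(y)\to I(z)),
\]
mentions $I$ twice. To avoid an exponential growth of formulas, we work instead with a formula $D(x,b)$ saying that $Z(b)$ is the truth value of $I(x)$.

Given $D(x,b)$, let $I_D(x)=\exists b\,(Z(b)\wedge D(x,b))$. Let $\Inv(D,G)$ be the sentence saying that:
\begin{itemize}
\item $=$ is a congruence for $D$;
\item $D(x,b)\leftrightarrow(Z(b)\leftrightarrow I_D(x))$ for all $x$ and $b$;
\item $I_D$ is inductive, and no $x$ satisfies both $I_D(x)$ and $G(x)$.
\end{itemize}
Define
\begin{align*}
I_0(p)\ =\ &\exists g\,\bigl(\Len(g,p)\wedge\forall ijc\,(\Rec(g,i,j,c)\to\Edge(f(i),f(j),c))\bigr),\\
D_0(x,b)\ =\ &Z(b)\leftrightarrow I_0(x),\\
D^+(x,b)\ =\ &\exists y_0z_0\,\forall yz\,\exists uv\,\Bigl[\forall wt\,\bigl((w=y\wedge t=u)\vee(w=z\wedge t=v)\to D(w,t)\bigr)\\
&\qquad\wedge\bigl(Z(b)\wedge E(x,y,z)\wedge Z(u)\to Z(v)\bigr)\\
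&\qquad\wedge\bigl(\neg Z(b)\wedge y=y_0\wedge z=z_0\to E(x,y,z)\wedge Z(u)\wedge\neg Z(v)\bigr)\Bigr].
\end{align*}
Put $D_{k+1}=D_k^+$. Since $D$ occurs once in $D^+$, the formula $D_k$ has length $O(k+1)$.

\begin{lemma}[Shortening lemma]\label{lem:short}
Let $D$ and $G$ be new relation symbols. The following sequents are valid, with $=$ treated as an ordinary symbol.
\begin{enumerate}
\item $\neg\Eq,\ \neg\Ext,\ \neg\Sk,\ \neg T,\ \Inv(D_0,Q)$.
\item $\neg\Eq,\ \neg T,\ \neg\Inv(D,G),\ \Inv(D^+,G^+)$.
\item $\neg\Inv(D,G),\ \neg\exists x\,(Z(x)\wedge G(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume $\Eq$, $\Ext$, $\Sk$ and $T$. By (\ref{t1}), $I_{D_0}$ is equivalent to $I_0$, and the first two parts of the invariant follow. By (\ref{t4}), $Z(p)$ implies $I_0(p)$.

Suppose that $g$ witnesses $I_0(p)$ and that $S(p,p')$ is true. Take $i<j$ as in (\ref{t5}). By (\ref{t7}) and $\Sk$ we have $P(i,f(i))$ and $P(j,f(j))$. So (\ref{t8}) gives $c$ with $\Col(c)$ and $\Edge(f(i),f(j),c)$. Take $g'$ as in (\ref{t5}) for this $c$, and suppose $\Rec(g',i',j',c')$. If $\Rec(g,i',j',c')$ is true, then $\Edge(f(i'),f(j'),c')$ follows from the choice of $g$. Otherwise $i'=i$, $j'=j$ and $c'=c$, and the same conclusion follows from $\Ext$ and $\Eq$. Thus $g'$ witnesses $I_0(p')$, and $I_0$ is inductive.

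If $I_0(p)$ and $Q(p)$ were both true, then (\ref{t6}) would give $i,j,k,c$ such that $f(i),f(j),f(k)$ and $c$ contradict (\ref{t9}).

(2) Assume $\Eq$, $T$ and $\Inv(D,G)$, and write $I$ for $I_D$. The first conjunct in $D^+$ is equivalent to $D(y,u)\wedge D(z,v)$. It says that $Z(u)$ and $Z(v)$ are the truth values of $I(y)$ and $I(z)$, and such $u,v$ exist by (\ref{t1}). So if $Z(b)$ is true, $D^+(x,b)$ is equivalent to $I^\circ(x)$. If $Z(b)$ is false, it is equivalent to $\exists y_0z_0\,(E(x,y_0,z_0)\wedge I(y_0)\wedge\neg I(z_0))$, which is $\neg I^\circ(x)$. Hence $I_{D^+}$ is equivalent to $I^\circ$, and the first two parts of the invariant follow.

By (\ref{t2}) and the inductiveness of $I$, $Z(x)$ implies $I^\circ(x)$. Suppose $I^\circ(x)$, $S(x,x')$, $E(x',y,z)$ and $I(y)$. With $w$ as in (\ref{t3}), two uses of $I^\circ(x)$ give $I(w)$ and then $I(z)$. So $I^\circ$ is inductive. Finally, suppose that $I^\circ(x)$ is true and that $y,z$ witness $G^+(x)$. From $Z(y)$ we get $I(y)$, and hence $I(z)$, which is incompatible with $G(z)$.

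(3) An element satisfying $Z$ satisfies $I_D$, and so does not satisfy $G$.
\end{proof}

\begin{theorem}[Lower bound]\label{thm:lower}
For $n\geq4$, the sentence $\Psi_n$ has a Skolem proof of length $O(n^2)$ and depth $O(n)$, whose views have size bounded independently of $n$. Every plain proof of $\Psi_n$ has a view with more than $2_n^0$ variables, and has more than $2_n^0$ lines.
\end{theorem}
\begin{proof}
By completeness, fix once and for all a proof of each sequent of Lemma~\ref{lem:short}. In the second proof, substitute $D_k$ and $G_k$ for $D$ and $G$, for each $k<n+2$. In the third, substitute $D_{n+2}$ and $G_{n+2}$. The results are proofs, because our axioms allow arbitrary formulas and the substitutions introduce no new free variables. Each has a bounded number of lines, views of bounded size, and length $O(n)$. Join them to the first proof by cuts on the sentences $\Inv(D_k,G_k)$ for $k\leq n+2$, and end with two $\vee$-rules. This is the required Skolem proof.

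The statement on plain proofs follows from Lemma~\ref{lem:cons} and Proposition~\ref{prop:views}, with $r=2_n^0$.
\end{proof}

Since the depth of a proof is at most its length, the two theorems give constants $\delta,c>0$ such that, for all large $\ell$,
\[
2^0_{\lfloor\delta\sqrt\ell\rfloor}\ \leq\ \Cost_\varphi(\ell)\ \leq\ 2^0_{\lceil c\ell\rceil}.
\]
In particular $\Cost_\varphi$ is not bounded by any elementary function, which answers Pudl\'ak's question. Theorem~\ref{thm:lower} also shows that the height $d+2$ in Theorem~\ref{thm:upper} cannot be replaced by a function that is $o(d)$.

\subsection{Application to Skolemisation and the $\varepsilon$-calculus}\label{sec:app}

Consider the sentence $\forall i\exists y\,\varphi\to\Psi_n$. Its hypothesis has a fixed proof, so its plain proofs also need $2_n^0-O(1)$ lines. Skolemising the single quantifier $\exists y$ gives $\Sk\to\Psi_n$, which has a proof of length $O(n^2)$ in logic with equality. Hence no elementary translation takes proofs of Skolemised sentences back to proofs of the original sentences, whatever cuts it introduces.

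Next, extend the predicate calculus with Hilbert's $\varepsilon$-terms, their critical axioms and their equality axioms. If we read $f(i)$ as $\varepsilon y\,P(i,y)$, then $\Sk$ is the closure of a critical axiom and $\Ext$ is the closure of an equality axiom. So this calculus has a non-elementary speed-up over the predicate calculus with cut, on sentences without $\varepsilon$.

We used $\Ext$ at just one place, in part (1) of Lemma~\ref{lem:short}. That use cannot be avoided, as we prove in Appendix~\ref{app:noext}.

\begin{proposition}\label{prop:noext}
Fix a relational vocabulary $L$ and a formula $\varphi(x,y)$ as in Section 2. A proof of $\neg\Eq,\neg\Sk,\Psi$ of length $\ell$ can be turned into a plain proof of $\Psi$ of length polynomial in $\ell$.
\end{proposition}

\section{Conclusion \& future work}

In first-order logic with equality, removing a Skolem function is in the worst case about as expensive as removing all cuts. In both cases the price is a tower of exponentials of height linear in the depth of the cuts. This already happens for one unary function, over a fixed vocabulary and with a fixed Skolem axiom. It follows that the coding hypothesis in Avigad's theorem cannot be dropped.

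Two questions remain. In terms of length alone, our bounds leave a gap between towers of height $\sqrt\ell$ and towers of height $\ell$. For logic without equality, Proposition~\ref{prop:noext} settles only the case of a unary Skolem function over a relational vocabulary. Its proof lets each variable carry the values of $f$ that will be needed, which is not possible for a function of two variables, and we make no claim about that case.

\begin{thebibliography}{99}
\bibitem{AB} J.~P. Aguilera and M.~Baaz. Unsound inferences make proofs shorter. \emph{J. Symbolic Logic} 84, 2019.
\bibitem{Aschieri} F.~Aschieri. Game semantics and the geometry of backtracking: a new complexity analysis of interaction. \emph{J. Symbolic Logic} 82, 2017.
\bibitem{Avigad} J.~Avigad. Eliminating definitions and Skolem functions in first-order logic. \emph{ACM Trans. Comput. Logic} 4, 2003.
\bibitem{BHW} M.~Baaz, S.~Hetzl and D.~Weller. On the complexity of proof deskolemization. \emph{J. Symbolic Logic} 77, 2012.
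\bibitem{BL} M.~Baaz and A.~Leitsch. On Skolemization and proof complexity. \emph{Fundamenta Informaticae} 20, 1994.
\bibitem{C11} P.~Clairambault. Estimation of the length of interactions in arena game semantics. \emph{FoSSaCS}, 2011. arXiv:1112.3053.
\bibitem{CK} P.~Clote and J.~Kraj\'{\i}\v{c}ek. Open problems. In \emph{Arithmetic, Proof Theory, and Computational Complexity}, Oxford University Press, 1993.
\bibitem{Coquand} T.~Coquand. A semantics of evidence for classical arithmetic. \emph{J. Symbolic Logic} 60, 1995.
\bibitem{Gerhardy} P.~Gerhardy. The role of quantifier alternations in cut elimination. \emph{Notre Dame J. Formal Logic} 46, 2005.
\bibitem{GG} R.~E. Greenwood and A.~M. Gleason. Combinatorial relations and chromatic graphs. \emph{Canadian J. Math.} 7, 1955.
\bibitem{HHM} R.~Hirsch, I.~Hodkinson and R.~D. Maddux. Provability with finitely many variables. \emph{Bull. Symbolic Logic} 8, 2002.
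\bibitem{Komara} J.~Komara. Efficient elimination of Skolem functions in $\mathrm{LK}^{\mathrm h}$. \emph{Arch. Math. Logic} 61, 2022.
\bibitem{Monk} J.~D. Monk. Nonfinitizability of classes of representable cylindric algebras. \emph{J. Symbolic Logic} 34, 1969.
\bibitem{deNivelle} H.~de Nivelle. Translation of resolution proofs into short first-order proofs without choice axioms. \emph{Information and Computation} 199, 2005.
\bibitem{Otto} M.~Otto. Epsilon-logic is more expressive than first-order logic over finite structures. \emph{J. Symbolic Logic} 65, 2000.
\bibitem{Pudlak} P.~Pudl\'ak. The lengths of proofs. In \emph{Handbook of Proof Theory}, Elsevier, 1998.
\bibitem{Schw} H.~Schwichtenberg. Proof theory: some applications of cut-elimination. In \emph{Handbook of Mathematical Logic}, North-Holland, 1977.
\bibitem{Zhang} W.~Zhang. Cut elimination and automatic proof procedures. \emph{Theoret. Comput. Sci.} 91, 1991.
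\end{thebibliography}

\appendix

\section{Naming the values of $f$}\label{app:remove}

\begin{proof}[Proof of Lemma~\ref{lem:naming}]
Unfold the proof into a tree, which has at most $2^{H+1}$ sequents. Rename variables so that the eigenvariables are distinct and each occurs only above its own inference. Every formula is a literal or an instance of a subformula of the last sequent. Hence $f$ is applied to a bound variable only in $\neg\Sk$, in $\neg\Ext$, and in the formulas $\exists x'(t=x'\wedge f(t)\neq f(x'))$. Call these formulas \emph{special}. Call a term \emph{critical} if it is the witness of an $\exists$-rule on a special formula. There are at most $2^{H+1}$ critical terms.

A term $f^j(z)$ is \emph{in scope} at a sequent if $z$ is not an eigenvariable, or if the inference with eigenvariable $z$ lies below that sequent. Choose distinct variables $[t]$ for the terms $t$, with $[z]=z$ when $z$ is a variable. In each sequent, delete the special formulas, and replace each maximal term $t$ without bound variables by $[t]$. Then add $\neg\Eq$ and, for all critical $s,t$ in scope, the formulas
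\[
\neg\varphi([t],[f(t)])\qquad\text{and}\qquad[t]=[s]\wedge[f(t)]\neq[f(s)].\tag{$\dagger$}
\]
The inferences on special formulas become trivial, since the formula that they add to the premise is special or is among $(\dagger)$. The other inferences remain correct, provided that we discharge the formulas $(\dagger)$ where new terms come into scope. This happens at the last sequent and just above each $\forall$-rule.

At such a place, treat the new critical terms from the bottom up, in order of increasing nesting of $f$. Let $t$ be the next one, and let $s$ range over those already treated on the branch. Consider
\[
A_t\ =\ \exists y\,\Bigl(\varphi([t],y)\wedge\bigwedge_s([t]=[s]\to y=[f(s)])\Bigr).
\]
This formula has a proof of polynomial length from $\Eq$ and the negations of the earlier formulas $(\dagger)$. Indeed, if $[t]=[s]$ for some $s$ we take $y=[f(s)]$, and otherwise we use the valid sentence $\forall x\exists y\,\varphi$. Cut on $A_t$, and apply the $\forall$-rule to $\neg A_t$ with eigenvariable $[f(t)]$. The new formulas $(\dagger)$ are then discharged by propositional reasoning and $\Eq$.

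It remains to check the eigenvariable condition. Write $t=f^j(z)$. The sequent at which $z$ comes into scope contains no term $f^i(z)$ with $i\geq1$. Among terms of the form $f^i(z)$, the formula $A_t$ and the earlier formulas $(\dagger)$ name only those with $i\leq j$. So $[f(t)]$ is new.

All formulas in the resulting plain proof, and the number of its lines, are polynomially bounded in $2^H$ and the length of $\Psi$.
\end{proof}

\section{Skolem functions without their equality axiom}\label{app:noext}

\begin{proof}[Proof of Proposition~\ref{prop:noext}]
We may assume that $y$ is free in $\varphi$. To each variable $x$ associate variables $x_0=x,x_1,\dots,x_\ell$, and let $K_k(x)=\bigwedge_{j<k}\varphi(x_j,x_{j+1})$, omitted when $k=0$. Define $A^*$ by replacing each maximal term $f^j(x)$ by $x_j$, and by setting
\[
(\exists xB)^*=\exists x_0\dots x_k\,(K_k(x)\wedge B^*),\qquad(\forall xB)^*=\forall x_0\dots x_k\,(K_k(x)\to B^*).
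\]
Here $k$ is the largest number such that $f^k(x)$ occurs in $B$ with $x$ free, and is $0$ if there is none. Translate a sequent $\Gamma$ into $\Gamma^*$ together with $\neg K_\ell(z)$ for each of its free variables $z$.

The translation commutes with negation, so axioms, propositional rules and cuts are preserved. Consider an $\exists$-rule with witness $f^i(z)$, where $x$ is free in $B$ and the instance occurs in the premise; the other cases are immediate. Then $i+k\leq\ell$, and $(B[f^i(z)/x])^*$ is $B^*$ with each $x_j$ replaced by $z_{i+j}$. The required instance of $K_k(x)$ is part of $K_\ell(z)$.

For a $\forall$-rule with eigenvariable $z$, we first discharge the last $\ell-k$ conjuncts of $K_\ell(z)$, starting from the end, by $\ell-k$ uses of $\forall x\exists y\,\varphi$. We then quantify $z_0,\dots,z_k$. The hypothesis $K_\ell(z)$ is discharged in the same way whenever a free variable $z$ disappears from a premise to the conclusion. Each inference is thus simulated in length polynomial in $\ell$.

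Finally, $\Eq^*=\Eq$ and $\Psi^*=\Psi$, while $\Sk^*$ is $\forall x_0x_1(\varphi(x_0,x_1)\to\varphi(x_0,x_1))$, which is removed by a cut.
\end{proof}

\end{document}
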